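\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qpb}{\overline{\QQ}_p}
\newcommand{\Zpb}{\overline{\ZZ}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bk}{\boldsymbol{\kappa}}
\newcommand{\fX}{\mathfrak{X}}
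\newcommand{\vp}{\varphi}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\geom}{\mathrm{geom}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[The main conjecture for non-ordinary symmetric squares]{The Iwasawa main conjecture for twisted symmetric squares of non-$p$-ordinary eigenforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of weight less than $p$ and level prime to $p$, non-ordinary at $p$ and with large Galois image. We prove the analytic Iwasawa main conjecture, as an equality and on every component of weight space, for the twists of the adjoint of $f$ by non-trivial Dirichlet characters of order and conductor prime to $p$. For $a_p(f)=0$, B\"uy\"ukboduk, Lei and Venkat had obtained one divisibility, up to two error terms, on some of the components. Our proof takes place in a Taylor--Wiles family through $f$, and combines Beilinson--Flach elements with base change to real abelian fields.
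\end{abstract}

\subjclass[2020]{11R23 (primary); 11F33, 11F67, 11F80 (secondary)}
\keywords{Iwasawa theory, symmetric square representations, non-ordinary primes, patching}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
Let $p\ge7$ be a prime. We identify $\mathbb C$ with $\Qpb$ and normalise the valuation by $\val(p)=1$. Let $f$ be a cuspidal newform of weight $k+2\ge2$, level $N$ prime to $p$ and nebentype $\epsilon_f$. Let $E/\Qp$ be a sufficiently large finite extension, with integers $\cO$ and uniformiser $\varpi$. We write $W_f$ for Deligne's representation, $\rho_f$ for a stable lattice in $W_f^*$, $\bar\rho$ for its reduction, and $\Ad$ for endomorphisms of trace zero. Dirichlet characters are viewed as Galois characters through geometric Frobenius elements. Let $\Gamma_1$ be the pro-$p$ part of $\Gal(\QQ(\mu_{p^\infty})/\QQ)$, let $\Lambda=\cO[[\Gamma_1]]=\cO[[T]]$, and let $\cH$ be the algebra of $E$-valued distributions on $\Gamma_1$. The Teichm\"uller character is $\omega$.

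Fix a Dirichlet character $\chi$ of conductor $N_\chi$ prime to $p$ and a root $\lambda$ of the Hecke polynomial of $f$ at $p$. Put $V=\Sym^2W_f^*(1)\otimes\chi$. The main conjecture compares the following two objects.

Let $\DD_\lambda\subset\DD=D^\dagger_{\rm rig}(W_f^*)$ be the saturated submodule of rank one such that $\vp=\lambda^{-1}$ on $D_{\rm cris}(\DD/\DD_\lambda)$; this is the labelling used for Beilinson--Flach elements in \cite{LZ16}. For $j\in\ZZ/(p-1)$, let $\DD^+_\lambda\subset D^\dagger_{\rm rig}(V)$ be the submodule induced by $\DD_\lambda\otimes\DD_\lambda$ if $\chi(-1)=(-1)^j$, and by $\DD_\lambda\otimes\DD$ otherwise. With unramified conditions away from $p$, it defines Pottharst's Selmer group $e_{\omega^j}\widetilde H^2_\Iw(\QQ,V,\DD_\lambda^+)$, a coadmissible $\cH$-module \cite{Pot}.

Let $\Sigma\not\ni p$ be a finite set of primes containing the divisors of $2NN_\chi$. A superscript $\Sigma$ means that all Euler factors at $\Sigma$ are removed. Starting from the geometric $p$-adic Rankin--Selberg $L$-function of \cite{LZ16} and the Kubota--Leopoldt $L$-function, defined on both halves of weight space as in \cite{Das,AL}, we set
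\begin{equation}\label{eq:Lp}
L_p(\Sym^2f_\lambda\otimes\chi^{-1},s)=\frac{L_p^{\geom,\Sigma}(f_\lambda,f_\lambda\otimes\chi^{-1},s)}{L_p^\Sigma(\epsilon_f\chi^{-1},s-k-1)}\prod_{\ell\in\Sigma}L_\ell(\Sym^2f\otimes\chi^{-1},s).
\end{equation}
This is the primitive version of the function $L_p^{\geom}(\Sym^2f_\lambda\otimes\chi^{-1})$ of \cite{BLV}. A priori it is only meromorphic.

\subsection{Main results}
We work under the following hypotheses.
\begin{itemize}
\item[\textbf{(FL)}] $k+2<p$, $\val(a_p(f))>0$, and the Hecke polynomial of $f$ at $p$ has distinct roots.
\item[\textbf{(Im)}] The image of $\rho_f$ contains a conjugate of $\SL_2(\Zp)$.
\end{itemize}

\begin{lthm}[\S\ref{sec:final}]\label{thmA}
Assume \textup{\textbf{(FL)}} and \textup{\textbf{(Im)}}, and that $\epsilon_f\chi^{-1}$ is non-trivial of order prime to $p$. For both roots $\lambda$ and every $j$, the module $e_{\omega^j}\widetilde H^2_\Iw(\QQ,V,\DD^+_\lambda)$ is $\cH$-torsion and
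\[
\Char_\cH\, e_{\omega^j}\widetilde H^2_\Iw(\QQ,V,\DD^+_\lambda)=e_{\omega^j}L_p(\Sym^2f_\lambda\otimes\chi^{-1})\cdot\cH .
\]
\end{lthm}

The hypotheses of \cite[Theorem C]{BLV} imply ours unless $k+2=p$. We therefore obtain:

\begin{corollary}
In the setting of \cite[Theorem C]{BLV} with $k+2\ne p$, the analytic main conjecture \cite[Conjecture 5.6.2]{BLV} holds once its $p$-adic $L$-function is given the primitive Euler factors at the primes dividing $N$. No change is needed if, for instance, $N$ is square-free and $\epsilon_f$ is trivial.
\end{corollary}

We deduce Theorem~\ref{thmA} from a main conjecture in Kato's form. Call a Dirichlet character \emph{tame} if $p^2$ does not divide its conductor, and write $G(\cdot)$ for Gauss sums.

\begin{lthm}[\S\ref{sec:unit}]\label{thmB}
Assume \textup{\textbf{(FL)}} and \textup{\textbf{(Im)}}. Let $\nu$ be an even tame character of order prime to $p$, unramified outside $\Sigma\cup\{p\}$, which is not a power of $\omega$. Let $H^i$ be the Iwasawa cohomology of $\Ad\rho_f(1)\otimes\nu^{-1}$ along the cyclotomic $\Zp$-extension, with ramification in $\Sigma\cup\{p\}$ and with $p$ inverted. Then $H^1$ has rank one, $H^2$ is torsion, and there are $\mathbf z\in H^1$ and $\Omega\in\mathbb C^\times$ such that
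\[
\Char(H^1/\Lambda[1/p]\,\mathbf z)=\Char H^2,\qquad
\cL_\lambda(\mathbf z)(\theta)=\Big(\frac{\epsilon_f(p)p^k}{\lambda^2}\Big)^{n}G\big((\nu\theta)^{-1}\big)\frac{L^\Sigma(\Ad f\otimes\nu\theta,0)}{\Omega}
\]
for all characters $\theta$ of $\Gamma_1$ of sufficiently large conductor $p^n$. Here $\cL_\lambda$ is the $(\lambda,\lambda)$-coordinate of Perrin-Riou's regulator.
\end{lthm}

\begin{remark}
These results fall short of the conjecture for all $f$ and $\chi$. We do not treat weights $k+2\ge p$, the untwisted adjoint $\chi=\epsilon_f$, or twists of order divisible by $p$. Both theorems ignore powers of $p$.
\end{remark}

\subsection{Review of earlier related work}
At ordinary primes, Euler system divisibilities for symmetric squares are proved in \cite{LZ19,LZ23,KRV}. The non-ordinary case was taken up by B\"uy\"ukboduk, Lei and Venkat \cite{BLV}; see also \cite{BL}. They assume $a_p(f)=0$, impose residual conditions on $\chi$, and take $j$ even in $[k+2,2k+2]$. They show that the characteristic ideal divides the imprimitive $p$-adic $L$-function multiplied by a Kubota--Leopoldt factor and by the characteristic ideal of the cokernel of a Coleman map. Arlandini and Loeffler \cite{AL} extended Dasgupta's factorisation \cite{Das} to non-ordinary forms. Loeffler and Zerbes \cite{LZ25} proved one divisibility for Pottharst's Selmer groups of Rankin--Selberg products. All of these divisibilities bound the Selmer group from above.

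We place $f$ in a patched family of fixed weight over a power series ring $A$, in which $a_p$ is a coordinate. At the prime $(\varpi)$ of $A$ the family behaves like an ordinary one, and divisibilities in $A$ can be tested in codimension one.

For the upper bound we let the two forms in a Beilinson--Flach element vary independently. The dual Selmer module is then supported in codimension two, so that the element is automatically a multiple of an algebraically defined class. On the diagonal, Dasgupta's units turn this into a divisibility with no Kubota--Leopoldt factor. Patched Galois cohomology is due to Sweeting \cite{Swe}. Making a Selmer complex generic by auxiliary primes chosen with commutators, and using its minors in place of Kolyvagin derivatives, is the method of Xu \cite{Xu}, who credits a manuscript of OpenAI and work of Fan and Wan. Our Lemma~\ref{lem:generic} is a version of it. The auxiliary twisting variables are akin to those of Kriz and Nordentoft \cite{KN}.

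For the lower bound we use congruences between base change forms and other Hilbert modular forms, an idea that goes back to Hida; see \cite{TU,Urb}. In \cite{TU} the required period relations come from non-vanishing results modulo $p$. We avoid both. Shimura's kernel for the symmetric square, used $p$-adically over $\QQ$ by Schmidt \cite{Sch}, shows that a ratio of two adjoint $L$-values of a base change form has its denominator bounded by a Selmer group. In such a ratio the periods cancel.

Twisting $f$ away from $p$ does not change Theorem~\ref{thmB}. In \S\S\ref{sec:local}--\ref{sec:lower} we thus assume that $\bar\rho$ has minimal conductor among its twists and that $\epsilon_f$ has order prime to $p$. We write $\sim$ for equality up to a unit, and $\mu(\cdot)$ for the least valuation of the coefficients of a power series.

\section{Local theory}\label{sec:local}
By Fontaine--Laffaille theory, $\bar\rho|_{G_{\Qp}}$ is absolutely irreducible. Its crystalline deformations with weights $0,k+1$ and determinant $\det\rho_f$ form a family $\rho_0$ over $A_0=\cO[[a]]$, where $a$ is the trace of $\vp^{-1}$. In this section we study $\rho_0$ at the height one primes of $A_0$.

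\subsection{Perrin-Riou functionals}\label{sec:wach}
The Wach module of $\rho_0$ has a basis in which $\vp^{-1}$ is a matrix over $A_0[[\pi]]$ that is constant modulo $\pi^{p-1}$. This follows from \cite[\S V.2]{Ber04}, whose construction is functorial.

Let $B$ be a power series ring over $A_0\widehat\otimes A_0$, or the group ring of a finite abelian $p$-group over one. Let $\rho,\rho'$ be the two pullbacks of $\rho_0$. Let $\VV$ be the twist of $\rho\otimes\rho'^*(1)\otimes\omega^{-i}$ by an unramified character whose value at Frobenius is transcendental over $A_0\widehat\otimes A_0$ modulo $\varpi$. By \cite[Appendix A]{Ber03} and \cite{Dee}, the Iwasawa cohomology of $\VV$ over $\Qp(\mu_{p^\infty})$ is
\[
\{y\in B[[\pi]]^4:\ t\Psi y=y\},\qquad \Psi y=\boldsymbol\psi(Qy).
\]
Here $Q$ is the matrix of $\vp^{-1}$ for $\rho\otimes\rho'^*(k+1)$, the unit $t$ comes from the unramified twist, and $\boldsymbol\psi$ is the usual left inverse of $\vp$.

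Let $\cR$ be a complete Noetherian local $B$-algebra of residue characteristic $p$ in which both copies of $a$ are units. The Hecke polynomials of $\rho$ and $\rho'^*(k+1)$ then have unit roots $\alpha,\alpha'\in\cR$, and other roots $\beta,\beta'$. Let $w_0$ be the left eigenvector of $Q(0)$ with eigenvalue $\alpha\alpha'$ that takes the value $1$ on a basis of the line $\Fil^0$. Put $Q_n=\vp^{n-1}(Q)\cdots\vp(Q)Q$. The limit $w=\lim(\alpha\alpha')^{-n}w_0Q_n$ exists over $\cR[[\pi]]$ and is unimodular. It satisfies
\begin{equation}\label{eq:w}
w\Psi y=\alpha\alpha'\,\boldsymbol\psi(wy),\qquad w\equiv(\alpha\alpha')^{-n}w_0Q_n \bmod \vp^n(\pi)^{p-1}.
\end{equation}
We regard $wy$ as a measure on $\Zp$ and define $L(y)\in\cR[[T]]$ by $L(y)(\theta)=\int_{\Zp^\times}x^k\omega^i\theta\,d(wy)$.

\begin{lemma}\label{lem:wach}
\textup{i)} If $\omega^i\theta$ has conductor $p^n>1$, then $e_\theta(y):=(\alpha\alpha')^nL(y)(\theta)$ lies in $B[\theta]$. At a $\Qpb$-point of $B$ with roots $\lambda,\lambda'$, the number $(\lambda\lambda')^{-n}e_\theta(y)$ is the $(\lambda,\lambda')$-coordinate of Perrin-Riou's regulator at $x^k\omega^i\theta$. In particular $e_\theta$ specialises to a non-zero multiple of $\exp^*$.

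\textup{ii)} On the diagonal $\rho=\rho'$, the map $L$ kills the scalar summand of $\VV$. On the adjoint summand it is non-zero modulo $T$ at the generic point of the special fibre.
\end{lemma}
\begin{proof}
The regulator is the restriction to $\Zp^\times$ of the distribution $\lim Q(0)^{-n}Q_ny$. As $k<p-1$, its value at $x^k\omega^i\theta$ is $Q(0)^{-n}\int x^k\omega^i\theta\,d(Q_ny)$. By the interpolation formula \cite[Appendix B]{LZ14} the last integral lies in $\Fil^0$, and is a non-zero multiple of $\exp^*$. Now \eqref{eq:w} gives i).

The first assertion of ii) holds since $w$ is symmetric. For the second, work modulo $\varpi$ in the symmetric part. Classes modulo $\varpi$ lift at the generic point, since $H^2$ vanishes there. For large $b$ the operator $1-t\Psi$ has a right inverse on the multiples of $\pi^b$, given by a geometric series in $t^{-1}Q^{-1}\vp$. The image of its kernel modulo $\pi^b$ is therefore described by finitely many linear equations, and we may work over $K_0(t)$, where $K_0=\mathrm{Frac}(A_0/\varpi)$.

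Suppose that $l=L(\cdot)(1)$ kills this kernel. Then $l=l'\circ(1-t\Psi)$ for a $\pi$-adically continuous functional $l'$ over $K_0(t)$. Expanding at $t=0$ gives $l'=\sum_n t^n\,l\circ\Psi^n$, so all the $l\circ\Psi^n$ vanish on the multiples of one power of $\pi$. This is false: by \eqref{eq:w}, $l\circ\Psi^n$ integrates $wy$ against a non-zero function supported on $p^n\Zp^\times$.
\end{proof}

These functionals descend to any specialisation of $\VV$ at which the local $H^2$ vanishes. For a tame character $\kappa$ we equip $\Ad\rho_0(1)\otimes\kappa^{-1}$ with the following \emph{finite condition} at $p$. If $\kappa$ is ramified, it is the fibre of $e_1$, where $1$ denotes the trivial character of $\Gamma_1$. If $\kappa$ is unramified, it is orthogonal to the Fontaine--Laffaille complex $[1-\vp:\Fil^0D\to D]$ of $\Ad\rho_0\otimes\kappa$.

In the unramified case the exponential map is induced by $1-\vp$ on $D/\Fil^0$. On determinants, the finite condition is thus given by the functional $\exp^*/\det(1-\vp|D)$. Here $\det(1-\vp|D)=(1-\alpha/\beta\sigma)(1-1/\sigma)(1-\beta/\alpha\sigma)$, with $\sigma=\kappa(p)^{-1}$. The argument of i) shows that $L(y)(1)$ lies in $B[\alpha,\alpha',1/\alpha\alpha']$ and specialises to the regulator at $x^k$. By \cite[Appendix B]{LZ14}, on the diagonal we have
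\begin{equation}\label{eq:unr}
L(y)(1)=k!\,\Big(1-\frac{p^k\sigma}{\alpha\alpha'}\Big)\Big(1-\frac1\sigma\Big)\Big(1-\frac{\beta}{\alpha\sigma}\Big)\frac{\exp^*(y)}{\det(1-\vp|D)} .
\end{equation}

\subsection{Crystalline deformations over ramified fields}
Let $K/\Qp$ be finite, with residue field of order $q$. Let $B_K$ be the reduced $\cO$-flat quotient of the fixed determinant lifting ring of $\bar\rho|_{G_K}$ whose $\Qpb$-points are crystalline of weights $0,k+1$ up to a quadratic twist. At such a point put
\[
x=q^{k+1}(X+X^{-1}),
\]
where $X$ is the ratio of the eigenvalues of the linear crystalline Frobenius. By \cite[Theorems 2.5.5 and 3.3.8]{Kis}, the bounded function $x$ lies in $B_K[1/p]$, and this ring is formally smooth, with the crystalline cocycles as tangent spaces. The ring $B_K[x]$ is finite over $B_K$, and restriction of $\rho_0$ gives a map $B_K[x]\to A_0$. Put $M_K=\widehat\Omega^1_{B_K[x]/\cO}\otimes A_0$.

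\begin{lemma}\label{lem:EG}
At each height one prime of $A_0$, the module $M_K$ is free, and $\Hom(M_K,A_0)$ is the saturated submodule of crystalline cocycles in $Z^1(K,\Ad\rho_0)$. Moreover $H^0(K,\Ad\rho_0/\varpi)=0$.
\end{lemma}
\begin{proof}
Only the prime $(\varpi)$ needs an argument. We may drop the condition on the determinant, which adds one free variable. By \cite[\S4.8]{EG}, the rings $B_K$ for varying residual representations are versal rings of a $p$-adic formal algebraic stack $\mathcal X$, flat and of finite type over $\cO$. It is the image of a stack of Breuil--Kisin--Fargues modules that is proper over it, and on the latter $x$ is a global function. Hence, on a smooth affine chart $\mathrm{Spf}\,C$ of $\mathcal X$, the rings $B_K[x]$ are, up to adding variables, the completions of one finite $C$-algebra $C[x]$.

Pull this chart back to the crystalline stack of $\Qp$, which is smooth over $\cO$ by Fontaine--Laffaille theory. We obtain a map $C[x]\to C_0$, where $\mathrm{Spf}\,C_0$ is a connected smooth chart through $\bar\rho|_{G_{\Qp}}$. Consider the following conditions on a point of $\mathrm{Spec}\,C_0/\varpi$:
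\begin{itemize}
\item at its image, $C[x]$ is smooth over $\cO$ and unramified over $C$;
\item $H^0(K,\Ad)=0$.
\end{itemize}
They are open, the second because the Herr complex is perfect \cite[\S5.1]{EG}. Their validity at the generic point implies the lemma. So it is enough to find one point where they hold.

Modulo $\varpi$ the function $x$ is a unit times a power of $a$, so it is non-constant. Choose a closed point where $H^0(\Qp,\Ad)=0$ and $x$ avoids a suitable finite set containing $0$. The representation there is a non-split extension of an unramified character $\bar\chi_2$ by a character $\bar\chi_1$. We can arrange that $\bar\chi_1/\bar\chi_2$ is different from $\omega^{\pm1}$ and has non-trivial square on $G_K$. The extension then stays non-split over $K$, which gives the second condition.

All characteristic zero points of the corresponding local factor of $B_K[x]$ have $x$ a unit, so they are ordinary. This factor is therefore the ring of ordinary lifts. It is a quotient of the lifting ring because $\bar\chi_1\ne\bar\chi_2$, and it is smooth because $H^2(K,\bar\chi_1/\bar\chi_2)=0$.
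\end{proof}

\section{Beilinson--Flach elements over Hecke algebras}
\subsection{The classes}
Let $S\supset\Sigma\cup\{p\}$ be finite. Let $\HH_S$ be the universal ring for deformations of $\bar\rho$ which are unramified outside $S$, are Fontaine--Laffaille at $p$, and have determinant $\det\rho_f$. By \cite[\S3]{DFG} it is a Hecke algebra and a reduced complete intersection, finite and flat over $\cO$. Its $\Qpb$-points are newforms $g$. Their $(S\smallsetminus p)$-depletions $g^S$ have a common level $N_S$ prime to $p$. The localised cohomology of $Y_1(N_S)$ is free of rank two over its Hecke algebra \cite[Theorem 2.1]{FJ}. It thus surjects onto the universal deformation $\rho$, and likewise onto $\rho^*(k+1)$ for the complex conjugate forms.

Let $M=mp^n$, where $p\nmid m$ and all primes of $S\smallsetminus p$ divide $m$. Push the Siegel unit ${}_cg_{0,1/M^2N_S}$ forward along $z\mapsto(z,z+1/M)$, with coefficients given by the $k$-th power of the determinant pairing. Applying the two surjections gives the Beilinson--Flach element
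\[
b_M\in H^1\big(\QQ(\mu_M),\rho\otimes\rho'^*(1)\big)
\]
with coefficients in $\HH_S\otimes\HH_S$. We need three of its properties; see \cite[\S3]{LLZ}, \cite[\S\S3.3, 5.4, 5.7]{KLZ} and \cite[\S3]{LZ16}.
\begin{itemize}
\item[(B1)] At every pair of newforms, $b_M$ lies in $H^1_g$ at $p$, so it is killed by $\exp^*$.
\item[(B2)] For a prime $\ell\nmid cpM$, the norm of $b_{\ell M}$ is $b_M$ times an operator which is congruent modulo $\ell-1$ to a unit times the Euler factor at $\ell$.
\item[(B3)] After adjoining and inverting roots $\alpha,\alpha'$, there are $p$-stabilised classes, norm compatible in $n\ge1$. At a character of conductor exactly divisible by $p^n>1$ they equal $(\alpha\alpha')^{-n}b_{mp^n}$. Their norm to $\QQ(\mu_m)$ is
\[
\Big(1-\frac{p^k\sigma}{\alpha\alpha'}\Big)\Big(1-\frac{\alpha\beta'}{p^{k+1}\sigma}\Big)\Big(1-\frac{\beta\alpha'}{p^{k+1}\sigma}\Big)\Big(1-\frac{\beta\beta'}{p^{k+1}\sigma}\Big)b_m,
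\]
where $\sigma$ is the arithmetic Frobenius at $p$.
\end{itemize}
We define $b_M^\flat$ by replacing the Schwartz function of the Siegel unit by its Fourier transform at the primes of $\Sigma$. It is a linear combination of translates at $\Sigma$ of classes of the previous kind, so (B1)--(B3) hold for it too.

Let $\bc$ denote the system of cyclotomic units $1-\zeta_{mp^n}$. The equivariant main conjecture for abelian fields \cite[Theorem 6.1]{BG} says that, on the even part, $\bc$ is the image of a basis of the inverse determinant of the Iwasawa cohomology of $\Zp(1)$ with ramification at $mp$.

\subsection{The scalar component}
On the diagonal we have $\rho\otimes\rho^*=\Ad\rho\oplus1$. Let $\pr$ be the second projection. For a character $\kappa$ modulo $M$, let $b(\kappa)$ and $\bc(\kappa)$ denote the images of our classes in the cohomology over $\QQ$ of the twists by $\kappa^{-1}$. Let $C_c(\kappa)=c^2-\kappa(c)^{\pm2}$ be the usual smoothing factor; the sign plays no role.

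\begin{proposition}\label{prop:unit}
Let $\kappa$ be even, with $\kappa(\ell)\ne1$ for all $\ell\in S$. Suppose that $\kappa$ is primitive modulo $M$, except possibly at primes of $S\smallsetminus p$ that divide $M$ exactly. Then at each newform $g$,
\[
\pr b(\kappa)=C_c(\kappa)\,\Theta(g,\kappa)\,\bc(\kappa),\qquad
\Theta(g,\kappa)=M^kG(\kappa^{-1})\frac{L^{S\smallsetminus p}(\Ad g\otimes\kappa,0)}{\Omega_S(g)},
\]
where the Gauss sum is taken modulo $M$ and $\Omega_S(g)$ is independent of $M$ and $\kappa$. For $b^\flat$, the right-hand side is divided by $\prod_{\ell\in\Sigma}\gamma_\ell(\End\rho_g\otimes\kappa,0)$, up to a unit independent of $g$. Up to a unit, $\Omega_S(f)$ is independent of $S$.
\end{proposition}
\begin{proof}
The argument is that of \cite{Das,AL}, and we keep track of $M$. The class $b_M$ is motivic and lifts to a product of Kuga--Sato varieties \cite{BC}. At $g$, the map $\pr$ is a constant multiple of the intersection with an algebraic cycle made from Hecke and twisting correspondences. So $\pr b(\kappa)$ comes from an eigenspace of $S$-units. Our assumption on $\kappa$ makes this eigenspace a line, detected by the archimedean regulator.

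By Beilinson's formula the regulator is a constant multiple of
\[
M^k\sum_{u\bmod M}\kappa^{-1}(u)\int_{Y_1(M^2N_S)(\mathbb C)}g^S(z+u/M)\,\overline{g^S(z)}\,\log|{}_cg_{0,1/M^2N_S}(z)|\,y^k\,dx\,dy .
\]
The factor $M^k$ is the effect of the two isogenies of degree $M$ on the determinant pairing. Kronecker's limit formula and Rankin's unfolding turn this into a constant multiple of
\[
C_c(\kappa)M^kG(\kappa^{-1})\frac{d}{ds}L^{S\smallsetminus p}(\End\rho_g\otimes\kappa,s)\Big|_{s=0}.
\]
The level enters the unfolding only through a factor $(M^2N_S)^{2s}$, so the constants do not depend on $M$ or $\kappa$. The regulator of $\bc(\kappa)$ is $-2\frac{d}{ds}L^{S\smallsetminus p}(\kappa,s)|_{s=0}$, and the formula follows on dividing.

The statement for $b^\flat$ is the local functional equation of the Rankin--Selberg integrals. Finally, up to a constant depending only on $k$, the number $\Omega_S(f)$ is a product of two periods, of $f^S$ and of its conjugate, relative to the saturated lattices in Betti cohomology. Depletion identifies these lattices for different $S$ by Ihara's lemma \cite[Proposition 1.4]{DFG}.
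\end{proof}

For an even tame $\kappa$ unramified outside $S$, of conductor $M_\kappa$, put
\[
\Theta_S^\flat(g,\kappa)=M_\kappa^kG(\kappa^{-1})\frac{L(\Ad g\otimes\kappa,0)}{\Omega_S(g)}\prod_{\ell\in S\smallsetminus p}L_\ell(\Ad g\otimes\kappa^{-1},1)^{-1}\ne0 .
\]
Consider the Selmer complex of $\Ad\rho_f(1)\otimes\kappa^{-1}$ with the finite condition at $p$ and strict conditions at $S\smallsetminus p$. It is acyclic after inverting $p$, because $H^1_f(F,\Ad W_f)=0$ for every real abelian field $F$ \cite[Theorem B]{NT}. Let $l_S(\kappa)$ be the valuation of its determinant.

\begin{defn}
The \emph{defect} of $\kappa$ is $d(\kappa)=\val\Theta^\flat_S(f,\kappa)-l_S(\kappa)$.
\end{defn}
The defect does not depend on $S$, since adding a prime changes both terms by the valuation of the same Euler factor.

\section{Patching and the upper bound}
In this section and the next we fix the following data.
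\begin{itemize}
\item A finite group of even tame characters $\nu$ of order prime to $p$, unramified outside $\Sigma\cup\{p\}$. We call them \emph{branches}.
\item A cyclic $p$-quotient $\Delta$ of $G_\QQ$, of prime conductor $\ell_0\in\Sigma$, in which all other primes of $\Sigma\cup\{p\}$ are inert. Its characters are denoted by $\eta$.
\item An element $\tau_0\in G_{\QQ(\mu_{p^\infty})}$ which generates $\Delta$, and two primes $c,c'>3$ outside $\Sigma\cup\{p\}$.
\end{itemize}

\subsection{Auxiliary primes}
Fix a non-principal ultrafilter on the positive integers; all limits in $i$ are taken along it. An \emph{auxiliary prime} is a sequence of primes $\ell^{(i)}$ tending $p$-adically to $1$. The characters of $p$-power order modulo $\ell^{(i)}$ define a homomorphism $\psi_\ell:\mathbf G\to\Zp$ on the ultrapower $\mathbf G$ of $G_\QQ$.

We use patched cohomology as in \cite[\S2]{Swe}. For finite coefficients one takes the ultraproduct of the cochain complexes, and for complete local coefficients one passes to the inverse limit. With finitely many auxiliary primes the residual cohomology is bounded. So the minimal models of the complexes have a limit, and base change, cup products and duality hold for it. Patched cochains are functions on powers of $\mathbf G$. By Chebotarev's theorem, as far as countably many cochains are concerned, any element of $\mathbf G$ fixing $\Zp(1)$ is the Frobenius at a new auxiliary prime.

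\begin{lemma}\label{lem:A}
There are a finite set $\mathcal Q$ of auxiliary primes, a power series ring $A$ over $A_0$, and a patched deformation $\rho$ of $\bar\rho$ over $A$, unramified outside $\Sigma\cup\mathcal Q\cup\{p\}$, with the following properties.
\begin{itemize}
\item[i)] It has determinant $\det\rho_f$, is $\rho_0$ at $p$ and $\rho_f$ at $\Sigma$, and specialises to $\rho_f$ at a point $f:A\to\cO$.
\item[ii)] At $q\in\mathcal Q$ it is a sum of two characters. A generator of inertia has eigenvalues $(1+y_q)^{\pm1}$, where $a,y_q$ are part of a coordinate system of $A$.
\item[iii)] The Frobenius at $q\in\mathcal Q$ agrees with $\tau_0$ on the branches and on $\Delta$. The ratio of its eigenvalues on $\rho_f$ is not a root of unity.
\end{itemize}
\end{lemma}
\begin{proof}
By \textbf{(Im)}, the group $H^1(G_{\QQ,\Sigma\cup p},\Ad\bar\rho(1))$ restricts injectively to the compositum of $\QQ^{\rm ab}$ and the field of $\bar\rho$. The usual argument gives Taylor--Wiles primes satisfying iii) at which this group is detected locally. We choose at least one, and take each Frobenius class twice, so that any single prime can be omitted.

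Consider patched deformations over Artinian $A_0$-algebras, equipped with isomorphisms to $\rho_0$ at $p$ and to $\rho_f$ at $\Sigma$. This functor is pro-representable. Since $q^{(i)}\to1$, there are no local obstructions at $\mathcal Q$. The remaining obstruction group is dual to the space of classes in $H^1(\Ad\bar\rho(1))$ that are locally trivial at $\mathcal Q$, which is zero. So the functor is smooth over $A_0$. The same vanishing for $\mathcal Q\smallsetminus q$ shows that $y_q$ is non-zero on the relative tangent space.
\end{proof}

Put $\HH_i=\HH_{\Sigma\cup\mathcal Q^{(i)}\cup p}$. By universality, $\HH_i$ maps to any given Artinian quotient of $A$ for almost all $i$. Thus a sequence of elements of the $\HH_i$ has a limit in $A$, and the same holds for cohomology classes.

Next choose auxiliary primes $\ell_1,\dots,\ell_s$, with $s\ge2$, which also satisfy iii). By Kummer theory we can arrange two further conditions on $\psi_{\ell_1},\dots,\psi_{\ell_s}$:
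\begin{itemize}
\item the primes of $\Sigma\cup\mathcal Q\cup\{p,c,c'\}$ have linearly independent images in $\Zp^s$;
\item each $\ell_j$ has non-zero image under some $\psi_{\ell_{j'}}$ with $j'\ne j$.
\end{itemize}
Write $\cO[[\Zp^s]]=\cO[[Y]]$, with $Y=(Y_1,\dots,Y_s)$. For a branch $\nu$, let $\bk$ be the product of $\nu$ and the tautological character with values in $\cO[[Y,T]][\Delta]$. We shall add further primes $\ell_j$ and variables $Y_j$; we call this an \emph{enlargement}. Selmer conditions away from $p$ are relaxed unless stated otherwise.

\subsection{Generic Selmer complexes}
Let $\VV$ be a specialisation of the twist by $\bk^{-1}$ of $\rho\otimes\rho'^*(1)$, $\Ad\rho(1)$ or $\cO(1)$ to a domain $R$ with fraction field $K$. In the first two cases we impose at $p$ the kernel of a non-zero functional on $H^1(\Qp,\VV_K)$. The Selmer complex is then given by a matrix of size $h\times(h+1)$, $h\times h$ or $h\times(h+1)$ respectively.

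\begin{lemma}\label{lem:generic}
Suppose that $\VV_K$ is absolutely irreducible, that some $Y_j$ is non-zero in $R$, and that $H^0$ and $H^2$ of $\VV_K$ vanish at $p$. At each other prime, suppose that the condition is relaxed and $H^2$ vanishes, or strict and $H^0$ vanishes. Then there is an enlargement by variables $Y'$, trivial on the decomposition groups at $\Sigma\cup\{p\}$, such that:
\begin{itemize}
\item the new Frobenius elements act on $\VV_K$ by the scalar $(1+Y_j)^{\pm1}$;
\item the entries of a minimal matrix over $R[[Y']]_{(Y')}$ have $K$-linearly independent linear terms.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\sigma$ generate the inertia at $\ell_j$. It acts on $\VV_K$ by a scalar $z$ with $z^2\ne1$. Adding a prime whose Frobenius acts by $z$ changes neither the Selmer group $H$ over $K$ nor the dual Selmer group $H'$. The derivative of the matrix along a character $\psi$ is the bilinear form $\langle\psi\cup u,u'\rangle$ on $H\times H'$. It suffices to show that a non-zero tensor $\sum_{r=1}^nu_r\otimes u'_r$, with the $u_r$ and the $u'_r$ linearly independent, is detected by one such form.

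Our local hypotheses embed $H$ and $H'$ in global cohomology. Let $\mathbf N\subset\mathbf G$ be the kernel of the action on $\VV_K$ and $\Zp(1)$. Restriction to $\mathbf N$ is injective, because $\sigma$ acts by scalars different from $1$. The representations $\VV_K$ and $\VV_K^*(1)$ are absolutely irreducible and are distinguished by $\sigma$. So the values of $(u_r,u_r')_r$ on $\mathbf N$ span $\VV_K^n\oplus\VV_K^*(1)^n$. Hence there are $g,g'\in\mathbf N$ with
\begin{equation}\label{eq:comm}
\sum_r\langle u_r(g),u'_r(g')\rangle-\langle u_r(g'),u'_r(g)\rangle\ne0 .
\end{equation}
The cocycle $\sum u_r\cup u_r'$ has values in $K(1)$ and trivial local invariants. It is therefore the coboundary of a cochain $\phi$, and \eqref{eq:comm} equals $\pm\phi([g,g'])$.

Choose $\ell$ and $\ell'$ with Frobenius elements $\sigma$ and $\sigma[g,g']$. These elements agree on all Kummer extensions, and are trivial on those attached to $\Sigma\cup\{p\}$. So $\psi_\ell$ and $\psi_{\ell'}$ vanish at $\Sigma\cup\{p\}$, and $\psi=\psi_{\ell'}-\psi_\ell$ vanishes on all the old decomposition groups.

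Compute $\sum\langle\psi\cup u_r,u_r'\rangle$ using the cochain $\psi\cup\phi$. Only $\ell$ and $\ell'$ contribute. Each contributes the value of $\phi$ at Frobenius, plus a term depending only on the values of $u_r,u_r'$ at Frobenius. The latter values are the same at both primes. The total is $\pm\phi([g,g'])\ne0$.
\end{proof}

\subsection{The divisibility}
Let $z$ be the image in $H^1$ of a basis of the inverse determinant of the patched cohomology of $\Ad\rho(1)\otimes\bk^{-1}$ over $A[[Y,T]][\Delta]$. Let $\cR$ be the completion of $A[[Y]]_{(\varpi)}$. We take $m$ to be the least common multiple of the prime-to-$p$ conductor of $\nu$ and all the primes in $\Sigma$, $\mathcal Q$ and $\{\ell_j\}$. The classes of (B3) then have a limit $\mathbf b$.

\begin{proposition}\label{prop:family}
After an enlargement, $L(z)$ is a unit of $\cR[[T]][\Delta]$, the class $\bc$ is non-zero modulo $\varpi$, $T$ and the augmentation ideal of $\Delta$, and on the diagonal
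\begin{equation}\label{eq:family}
\pr\mathbf b=C_c\,U_\nu\,L(z)\,\bc\qquad\text{with}\quad U_\nu\in A[[Y,T]][\Delta].
\end{equation}
Under a further enlargement, the new $U_\nu$ restricts to a unit times the old one.
\end{proposition}
\begin{proof}
\emph{Step 1: the prime $(\varpi)$.} Apply Lemma~\ref{lem:generic} to the two summands on the diagonal, modulo $\varpi$, $T$ and the augmentation ideal. The local groups $H^0$ and $H^2$ vanish since $Y$ is generic, and the functional is non-zero by Lemma~\ref{lem:wach}. This gives the first two assertions.

Now work over $B=(A\widehat\otimes A)[[Y]][\Delta]$. Let $\cR'$ be its completed local ring at the generic point of the special fibre of the diagonal. Over $\cR'[[T]]$ the cohomology of $\VV=\rho\otimes\rho'^*(1)\otimes\bk^{-1}$ is free of rank two in degree one, and $L$ is surjective on it. The kernel of $L$ is generated by the contraction $\mathbf b^{\rm alg}$ of $L$ with a basis of the inverse determinant over $B[[T]]$.

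A fixed $p$-power multiple of $e_\theta$ is the cup product with a local class independent of $i$. So (B1) passes to the limit, and $L(\mathbf b)$ vanishes at every $\theta\ne1$. Hence $L(\mathbf b)=0$, and $\mathbf b=C_c\,U\,\mathbf b^{\rm alg}$ with $U\in\cR'[[T]]$. On the diagonal we have $\mathbf b^{\rm alg}\sim L(z)\bc$. This proves \eqref{eq:family} with $U_\nu\in\cR[[T]][\Delta]$. An enlargement multiplies both $\mathbf b$ and $\mathbf b^{\rm alg}$ by the new Euler factors, by (B2), which proves the last assertion.

\emph{Step 2: primes of characteristic zero.} Fix $\theta\ne1$ and $\eta$, and let $R$ be the regular ring $(A\widehat\otimes A)[[Y]]\otimes\cO[\theta,\eta]$. The element $C_cU(\theta,\eta)$ lies in $\mathrm{Frac}\,R$. It is the ratio of $b(\bk)$ to the vector of maximal minors of the Selmer complex defined by $e_\theta$.

Let $P\not\ni p$ be a height one prime of $R$ which does not divide $\mathcal E=\prod_{\ell\in\Sigma}L_\ell(\End\rho_f\otimes\bk,0)^{-1}$. We check the hypotheses of Lemma~\ref{lem:generic} for $R/P$.
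\begin{itemize}
\item One of $Y_1,Y_2$ is non-zero.
\item An isomorphism $\Ad\rho\cong\Ad\rho'$ would force both $a=\pm a'$ and $1+y_q=(1+y_q')^{\pm1}$, which is impossible in codimension one. So the semisimple representation $\rho\otimes\rho'^*$ is absolutely irreducible.
\item At $p$ the groups $H^0$ and $H^2$ vanish, since $\theta$ is ramified and $\rho,\rho'$ are crystalline.
\item The local $H^2$ vanishes at $\Sigma$ by the choice of $P$. At $q\in\mathcal Q$ and at $\ell_j$ it is supported in codimension two. Indeed, inertia imposes an equation on $y_q,y'_q$ or on $Y_j$, and Frobenius imposes an equation involving other variables.
\end{itemize}
After the enlargement given by the lemma, the entries of the matrix are part of a regular system of parameters at $(P,Y')$. Its maximal minors have no common factor, so they generate its kernel. The Beilinson--Flach class of the enlarged level is thus a multiple of the vector of minors. Put $Y'=0$. The new Euler factors are units at $P$, so $C_cU(\theta,\eta)$ is regular at $P$. Restricting to the diagonal, we see that the poles of $U_\nu(\theta,\eta)$ lie on $pC_c\mathcal E=0$.

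\emph{Step 3: the Euler factors.} Repeat Step 2 with $b^\flat$, with $c'$ in place of $c$, and with strict conditions at $\Sigma$. Now $P$ is taken prime to $\mathcal E^\flat=\prod_{\ell\in\Sigma}L_\ell(\End\rho_f\otimes\bk^{-1},1)^{-1}$. Then $H^0$ vanishes modulo $P$ at $\Sigma$. The local $H^1$ over $R_P$ is therefore zero, and $b^\flat$ satisfies the strict conditions. We obtain a function $U^\flat$ on the diagonal with poles on $pC_{c'}\mathcal E^\flat=0$.

The strict and relaxed determinants differ by $\mathcal E^\flat/\mathcal E$, up to a unit. The same is true of $\pr b^\flat/C_{c'}$ and $\pr b/C_c$. This follows from Proposition~\ref{prop:unit}, which applies at a Zariski dense set of torsion values of $Y$, since $\gamma$-factors interpolate in families \cite[Theorem 1.1]{HM} and $\rho$ is $\rho_f$ at $\Sigma$. Hence $U^\flat\sim U_\nu(\theta,\eta)$.

The elements $C_c\mathcal E$ and $C_{c'}\mathcal E^\flat$ are coprime. For factors at different primes this follows from the linear independence of their images in $\Zp^s$. For the two factors at one prime $\ell$ it follows from purity: the zeros occur where $\bk(\ell)$ is a Weil number of weight at least $0$ and at most $-2$ respectively. So $U_\nu(\theta,\eta)$ has poles at most along $p=0$.

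It follows that, for every $n$, the remainder of $U_\nu$ modulo $((1+T)^{p^n}-1)/T$ has coefficients in $\cR\cap A[[Y]][1/p]=A[[Y]]$. These remainders converge coefficientwise to $U_\nu$, and $A[[Y]]$ is closed in $\cR$.
\end{proof}

Let $z_f$ be defined like $z$, for $\rho_f$ over $\Lambda[\Delta]$ and $S=\Sigma\cup\{p\}$.

\begin{corollary}\label{cor:upper}
There is $u_\nu\in\Lambda[\Delta]$, equal to $U_\nu(f,Y=0)$ up to a unit, with the following properties.
\begin{itemize}
\item[i)] If $\nu\eta(\tau_0)\ne1$, then $\Theta(f,\nu\eta\theta)=u_\nu(\theta,\eta)\,e_\theta(z_f(\eta))$ for all $\theta$ of large order.
\item[ii)] If $\eta\ne1$, then $d(\nu\eta)=\val u_\nu(1,\eta)$.
\end{itemize}
\end{corollary}
\begin{proof}
Specialise \eqref{eq:family} at $\theta$, $\eta$ and $f$, and remove the auxiliary primes in reverse order. Both sides acquire the same Euler factors, by (B2) for the $\ell_j$ and by Proposition~\ref{prop:unit} for $\mathcal Q$. The factors introduced by Lemma~\ref{lem:generic} are non-zero functions of the earlier variables. The others are non-zero at $Y=0$, by Lemma~\ref{lem:A} iii). Cancelling them gives i).

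For ii), take $\theta=1$ and keep the variables $Y$ at first. If $\nu$ is unramified at $p$, the class $\bc$ is $1-1/\sigma$ times the cyclotomic unit of level $m$. The factor in (B3) is the product of $1-1/\sigma$ and the factor in \eqref{eq:unr}, up to the unit $k!$. So we may cancel it and replace $L$ by the finite condition. As in Step 3, we may also pass to $b^\flat$ and to strict conditions at $\Sigma$. Now put $Y=0$ as before. Proposition~\ref{prop:unit} applies to $\nu\eta$ by our choice of $\Delta$, and gives ii).
\end{proof}

\section{Base change and the lower bound}\label{sec:lower}
Our goal in this section is to show that $u_\nu$ has no zeros. Let $F$ be a real abelian field, of degree $d_F$ and discriminant $D_F$, unramified outside $\Sigma\cup\{p\}$. We use $S$ also for the set of places of $F$ above it.

\subsection{An integral kernel}
For $v\mid p$, with residue field of order $q$, put
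\[
s_n(X)=\sum_{|r|\le n}X^r,\qquad h_n=q^{(k+1)n}s_n(X).
\]
Then $h_n$ is a monic polynomial of degree $n$ in $x=q^{k+1}(X+X^{-1})$, and
\begin{equation}\label{eq:h}
xh_n=h_{n+1}+q^{2k+2}h_{n-1}.
\end{equation}
Below, $\Pi$ denotes a cuspidal representation of $\mathrm{GL}_2$ over $F$, of parallel weight $k+2$ and taken up to twist. We require that its adjoint Galois representation lifts $\Ad\bar\rho$, and that $\Pi$ is locally a twist of an unramified representation outside $S\smallsetminus p$. Thus $h_n(\Pi_v)$ is defined for $v\mid p$. Let $\mathbb T$ be the spherical Hecke algebra of $\SL_2$ away from $S$, over $\cO$.

\begin{proposition}\label{prop:kernel}
Let $\psi$ be a totally even Hecke character of finite order, unramified outside $S$ and wildly ramified at all $v\mid p$. Let $\mathfrak f$ be the $p$-part of its conductor, and let $\sigma\in G_{F(\mu_{p^\infty})}$. For every finite set $\mathcal P_0$ of representations $\Pi$, there are a finite set $\mathcal P\supset\mathcal P_0$ and numbers $H(\Pi)$ such that
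\[
\sum_{\Pi\in\mathcal P}H(\Pi)\,t(\Pi)\prod_{v|p}h_{n_v}(\Pi_v)\in\Zpb\qquad(t\in\mathbb T,\ n_v\ge n_0),
\]
where $n_0$ depends only on $\mathfrak f$. For $\Pi\in\mathcal P_0$ we have, up to a unit independent of $\Pi$,
\begin{equation}\label{eq:H}
H(\Pi)=(1-\psi(\sigma)^2)\,N\mathfrak f^{\,k+1/2}\,\frac{\pi^{2d_F}L^S(\Ad\Pi\otimes\psi,0)}{D_F^{3/2}\,L^{S\smallsetminus p}(\Ad\Pi,1)} .
\end{equation}
\end{proposition}
\begin{proof}
We use the standard additive character, self-dual measures, and $d^\times t=dt/|t|$. Write $\mathbf m(t)$, $\mathbf n(x)$ and $\mathbf w$ for the usual elements of $\SL_2$. Let $\vartheta$ be the theta series of a Schwartz function $\phi=\otimes\phi_v$ in one variable. Let $\mathsf E(s)$ be the metaplectic Eisenstein series induced from $\psi|\cdot|^{s-1/2}$, with Weil index opposite to that of $\vartheta$, multiplied by $L^S(\psi^2,2s)$. Write $k=2j+j'$ with $j'\in\{0,1\}$. We take unramified data outside $S$, and the following data elsewhere.
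\begin{itemize}
\item At a real place, $\vartheta$ is holomorphic of weight $j'+1/2$. The section has weight $2j+3/2$ and value $j!/(2\pi)^{j+1}$ at the identity.
\item At $v\in S\smallsetminus p$, the function $\phi_v$ is the characteristic function of a small open subgroup $\mathcal U_v$ of the principal units. The section is supported on the Borel subgroup times a very small group of lower unipotent matrices, and is $1$ on that group.
\item At $v\mid p$, the function $\phi_v$ is $\psi_v$ on the units and $0$ elsewhere. The section is supported on the big cell, with value $\widehat\Phi(x)$ at $\mathbf w\mathbf n(x)$. Here $\Phi$ is the characteristic function of $-(\cO_{F_v}^\times)^2$.
\end{itemize}

\emph{Integrality.} For $n\neq0$, let $\chi_{-n}$ be the character of $F(\sqrt{-n})$. The $n$-th Fourier coefficient of $\mathsf E(s)$ is $L^S(\psi\chi_{-n},s)$ times a finite product of entire local factors \cite{Shi85}. At a place above $\ell\ne p$, the local factor at $s=0$ is integral away from $\ell$.

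A genuine automorphic form with only a constant term is zero, and $\psi^2\ne1$. So $\mathsf E(s)$ is regular at $s=0$. The value $L^S(\psi\chi_{-n},0)$ vanishes unless $n$ is totally positive. It becomes $p$-integral on multiplication by $1-\psi(\sigma)^2$, by \cite{DR}.

At a real place the local integral is a multiple of $\int(x+iy)^{-j-1}(x-iy)^{j+1/2}e^{-2\pi inx}dx$. For $n>0$ it is given by the residue at $x=-iy$. With our normalisation it is a unit times $y^{j+3/4}e^{-2\pi ny}$ times a form of degree $j$ in $n$ and $(4\pi y)^{-1}$ over $\ZZ[1/2]$. So $\vartheta\mathsf E(0)$ is nearly holomorphic of weight $k+2$ and of degree at most $j$ in each variable. Let $\mathsf H$ be $1-\psi(\sigma)^2$ times its holomorphic projection. This projection only introduces denominators dividing a power of $k!$.

Let $y$ be a finite idele that is trivial at $S\smallsetminus p$. Let $a(y)$ be the Fourier coefficient of index $1$ of $\mathsf H$ at $\mathbf m(y)$, multiplied by $|y|_p^{-k-2}$. It is a sum over $\xi\in F$, with $n=1-\xi^2$. The constant term of $\mathsf E$ does not contribute, by our choice at $p$. Up to roots of unity, the places above $p$ contribute $|y|_p^2\,\phi_p(\xi y)\,\Phi(ny^2)$. Each real place contributes a polynomial of degree at most $k$ in $\xi$ with $p$-integral coefficients. Since $\xi y$ is a unit at $p$, the number $a(y)$ lies in $\Zpb$ whenever $y$ is integral at $p$.

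This integrality is preserved by $\mathbb T$. We may therefore replace $\mathsf H$ by its component at the maximal ideal of $\Ad\bar\rho$, which is cuspidal.

\emph{Spectral components.} The representations that now occur are not dihedral. Combine the unfolding of Shimura's integral \cite[\S5]{GJ} with the Rankin--Selberg formula for the Petersson product. The factors $\zeta_F^S(2)$ cancel. Up to a power of $2$, the $\Pi$-component of $a(y)$, for $y$ supported at $p$, is
\[
(1-\psi(\sigma)^2)\frac{L^S(\Ad\Pi\otimes\psi,0)}{L^S(\Ad\Pi,1)}\prod_{v\in S\cup\infty}J_v .
\]
To define $J_v$, represent the local zeta integral by a Whittaker function, using the pairing $\int WW'd^\times t$ on Kirillov models. Then $J_v$ is the normalised value of that function at $\mathbf m(y_v)$.

At a real place the zeta integral and the pairing are Gamma integrals, and
\[
J_v\sim\frac{j!}{(2\pi)^{j+1}}\cdot\frac{\pi\,\Gamma(j+j'+\frac12)}{(4\pi)^{j+j'+1/2}}\cdot\frac{(4\pi)^{k+2}}{(k+1)!}\sim\pi^2 .
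\]
At $v\in S\smallsetminus p$, pair with the characteristic function of $\mathcal U_v^2$ in the Kirillov model. If the data are small enough in terms of $\mathcal P_0$ and $\psi$, both integrands are constant on their supports. So $J_v$ is a ratio of volumes of pro-$\ell$ groups, and is a unit independent of $\Pi\in\mathcal P_0$.

Let $v\mid p$, and let $c_v$ and $d_v$ be the exponents of $\mathfrak f$ and of the different. The form $\mathsf H$ is invariant under $\mathbf m(\cO_{F_v}^\times)$ and under an open subgroup depending only on $c_v$. Once $y_v$ is small in terms of $c_v$, only the twists of unramified and of Steinberg representations contribute to $a(y)$. The latter are removed on replacing $a(y)$ by $a(\varpi_vy)-q^ka(y)$.

For the former, let $y_v$ have order $c_v+n$ with $n\geq0$. In the zeta integral over the big cell, the integral over $\mathbf n(x)$ produces $\Phi(y_v^2-\xi^2)$, which is $1$ on the support of $\phi_v$. What remains is
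\[
J_v\sim|y_v|^{-k-2}\int\mathsf j(t^2y_v^2)\,|t|^{-1}\psi_v(t)\,\widehat\phi_v(2t)\,d^\times t .
\]
Here $\mathsf j$ is the Bessel function, that is, the kernel of $\mathbf w$ on the Kirillov model, normalised by the central character. Its expression as a Kloosterman integral \cite{Sou} gives the value $q^{-n+d_v/2}(s_n-q^{-1}s_{n+1})$ on elements of order $2n-2d_v$.

The function $\psi_v(t)\widehat\phi_v(2t)$ is supported on the elements of order $-c_v-d_v$, a set of volume $(1-q^{-1})q^{-d_v/2}$. Since $c_v\ge2$, its value there is a root of unity times $q^{-(c_v+d_v)/2}$. Hence
\[
J_v\sim q^{c_v(k+1/2)-3d_v/2}\,(1-q^{-1})\,q^{(k+1)n}(s_n-q^{-1}s_{n+1}),
\]
with a unit independent of $n$ and $\Pi$. The operation $a(\varpi_vy)-q^ka(y)$ turns the right-hand side into
\[
q^{c_v(k+1/2)-3d_v/2}\,(1-q^{-1})(1-X/q)(1-1/qX)\,h_{n+1}.
\]
The three middle factors are $L_v(\Ad\Pi,1)^{-1}$. This proves \eqref{eq:H}.
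\end{proof}

\subsection{Congruences with base change forms}
Let $\fX$ be a group of characters of the form $\nu\eta$, and let $F$ be its field. Fix an index $i$, write $\HH=\HH_i$, and let $S$ consist of $\Sigma$, $p$ and all auxiliary primes at index $i$. Let $\mathcal P$ be a finite set containing the base changes $g_F$ of all the points $g$ of $\HH$. Let $\HH^F\subset\prod_{\mathcal P}\Qpb$ be the algebra generated by $\mathbb T$ and the functions $x_v$ for $v\mid p$.

\begin{proposition}\label{prop:fitting}
There are $\delta\in\HH$ and an integer $c_0$ independent of $i$ with the following properties.
\begin{itemize}
\item[i)] Suppose that $t\mapsto\sum_\Pi\tau(\Pi)t(\Pi)$ maps $\HH^F$ to $\Zpb$. Then $g\mapsto \mathsf a(g)\delta(g)\tau(g_F)$ lies in $\HH\otimes\Zpb$ for all $\mathsf a\in\mathfrak m_{A_0}^{c_0}$.
\item[ii)] $\val\delta(f)\le\sum_{\kappa\in\fX}l_S(\kappa)$, and the difference is independent of $i$.
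\end{itemize}
Adding a prime $\ell$ to $S$ multiplies $\delta$ by $L_\ell(\Ad g_F,1)^{-1}$, up to a unit.
\end{proposition}
\begin{proof}
As $p$ is odd, each $\Pi$ has a unique twist whose Galois representation deforms $\bar\rho|_{G_F}$ with determinant $\det\rho_f$. Since $\Ad\bar\rho|_{G_F}$ is absolutely irreducible, the traces of the adjoint generate the deformation ring over $F$, and this ring surjects onto $\HH$. So $\HH^F$ carries a Galois representation, receives maps from the rings $B_{F_v}[x]$, and surjects onto $\HH$. Let $I$ be the kernel, and put $\mathcal M=\Omega^1_{\HH^F/\cO}\otimes\HH$.

Since $\HH$ is a reduced complete intersection, the sequence $0\to I/I^2\to\mathcal M\to\Omega^1_{\HH/\cO}\to0$ is exact. Its last term has a square presentation, with determinant $\mathfrak d$ say, and $\Hom(\HH,\cO)$ is generated by $\mathfrak d^{-1}\mathrm{Tr}$. Thus an element of $\Fitt\mathcal M$ has the form $\mathfrak d\bar t$, with $t\in\Fitt_{\HH^F}(I)\subset\mathrm{Ann}(I)$. The functional $\tau(t\,\cdot)$ factors through $\HH$. So i) holds with any element of $\Fitt\mathcal M$ in place of $\mathsf a\delta$.

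A derivation of $\HH^F$ into a finite $\HH$-module $W$ gives a global cocycle with values in $\Ad\rho\otimes W$, together with compatible elements of $\Hom(M_{F_v},W)$ for $v\mid p$. It is determined by these data modulo coboundaries. So $\mathcal M$ is a quotient of the module $\mathcal M'$ that represents such data.

Replace each $M_{F_v}$ by its bidual, which is free over $A_0$. By the Euler characteristic formula, the resulting module $\mathcal M''$ has a square presentation. Let $\delta$ be its determinant. By Lemma~\ref{lem:EG}, the kernel and cokernel of $\mathcal M'\to\mathcal M''$ are killed by a fixed power of $\mathfrak m_{A_0}$. The sizes of the presentations are bounded independently of $i$. Hence $\mathfrak m_{A_0}^{c_0}\delta\subset\Fitt\mathcal M'\subset\Fitt\mathcal M$ for some $c_0$, which proves i).

By duality, $\delta$ is the determinant of a Selmer complex for $\Ad\rho(1)$ over $F$. Its conditions are strict at $S\smallsetminus p$, and at $p$ they are orthogonal to
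\[
C_f=\bigoplus_{v|p}\big[\Ad\rho_0\to\Hom(M_{F_v},A_0)\big].
\]
This gives the last assertion.

For ii), decompose under the inertia group at $p$ in $\Gal(F/\QQ)$, whose order is prime to $p$. Define a perfect complex $C'_f$ over $A_0[\Gal(F/\QQ)]$ as follows. Its invariant part is the Fontaine--Laffaille complex over the maximal unramified subextensions of the $F_v$. Its complementary part is free of rank one, placed in degree one.

The invariant part maps to $C_f$ by restriction of deformations. On the complementary part, the local $H^2$ of $\Ad\rho_0(1)$ vanishes at every height one prime of $A_0$; at $(\varpi)$ this is part of Lemma~\ref{lem:EG}. At such a prime, $e_1$ is therefore the cup product with a class in $\bigoplus_v H^1(F_v,\Ad\rho_0)$. This class is crystalline by Lemma~\ref{lem:wach}, so it comes from $C_f$ by Lemma~\ref{lem:EG}.

We obtain a map $C_f'\to C_f$ in codimension one, which is a quasi-isomorphism in characteristic zero. Its determinant lies in $A_0$, as $A_0$ is normal. At $f$, the Selmer complex defined by $C'_f$ is perfect over the group ring, so its determinant has valuation $\sum_\kappa l_S(\kappa)$. This proves ii).
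\end{proof}

\subsection{The main inequality}
For $\kappa=\nu\eta$, write $u_\kappa=u_\nu(\cdot,\eta)\in\Lambda[\eta]$, and define $U_\kappa$ and $z_\kappa$ in the same way.

\begin{theorem}\label{thm:ineq}
Let $\psi_0=\nu_0\eta_0$ be such that $\kappa\psi_0$ is non-trivial on $\Delta$ for all $\kappa\in\fX$. Then
\[
\sum_{\kappa\in\fX}d(\kappa)\le\sum_{\kappa\in\fX}\mu(u_{\kappa\psi_0}).
\]
\end{theorem}
\begin{proof}
Enlarge $\cO$ to contain the values of all the $\eta$. By Corollary~\ref{cor:upper} i), the series $U=\prod_\kappa U_{\kappa\psi_0}\in A[[Y,T]]$ is non-zero at $f$. Let $\mathsf u\in A$ be a greatest common divisor of its coefficients. Then $\val\mathsf u(f)\le\sum\mu(u_{\kappa\psi_0})$.

At index $i$, consider the function
\[
r_i(g)=\delta(g)\Big/\prod_{\kappa\in\fX}\Theta^\flat_S(g,\kappa)
\]
on the points of $\HH_i$, where we use the periods attached to $\HH_i$. An enlargement changes it only by a unit. By Proposition~\ref{prop:fitting}, the number $\val r_i(f)$ is independent of $i$ and is at most $-\sum d(\kappa)$. It remains to show that $\val r_i(f)+\val\mathsf u(f)\ge0$.

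Let $\theta\ne1$, and let $\mathsf y$ be a finite order character of $\Zp^s$. Put
\[
N(\theta,Y)=U(\theta,Y)\prod_{\kappa\in\fX}e_\theta(z_{\kappa\psi_0}).
\]
For $\mathsf y$ outside a proper Zariski closed set, Proposition~\ref{prop:unit} applies to the characters $\kappa\psi_0\theta\mathsf y$, and the limit of $C_c\bc$ is non-zero at them. We only use such $\mathsf y$. The functions $N_i(\theta,\mathsf y)=\prod_\kappa\Theta(\cdot,\kappa\psi_0\theta\mathsf y)$ then have bounded denominators. By \eqref{eq:family}, their limit is $N(\theta,\mathsf y)$.

Apply Proposition~\ref{prop:kernel} to $\psi=\psi_0\theta\mathsf y$, with $\sigma$ a generator of inertia at $\ell_1$. The conductor-discriminant formula gives
\[
N_i(\theta,\mathsf y)(g)\sim(D_FN\mathfrak f)^{k+1/2}\,L^S(\Ad g_F\otimes\psi,0)/\Omega(g)^{d_F}.
\]
Together with the functional equation of $L(\Ad g_F,s)$, it also gives
\[
\prod_\kappa\Theta^\flat_S(g,\kappa)\sim D_F^{k+1/2}\,D_F^{3/2}\pi^{-2d_F}\,L^{S\smallsetminus p}(\Ad g_F,1)/\Omega(g)^{d_F}\cdot\varepsilon(g).
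\]
The implied units are independent of $g$, and $\varepsilon(g)$ is the prime-to-$p$ part of the $\varepsilon$-factor, which is a $p$-adic unit. We absorb $\varepsilon$ into $r_i$; this does not change $\val r_i(f)$. Then \eqref{eq:H} becomes
\[
\delta(g)H(g_F)\sim(1-\mathsf y(\sigma)^2)\,r_i(g)\,N_i(\theta,\mathsf y)(g).
\]
Each $x_v$ is integral over $B_{F_v}$. By \eqref{eq:h}, the functional in Proposition~\ref{prop:kernel} is therefore integral on all of $\HH^F$ once the $n_v$ are at least some $n$ independent of $i$. Proposition~\ref{prop:fitting} now yields
\begin{equation}\label{eq:int}
\mathfrak a\cdot(1-\mathsf y(\sigma)^2)\,r_i\,N_i(\theta,\mathsf y)\subset\HH_i\otimes\Zpb,\qquad
\mathfrak a=\mathfrak m_{A_0}^{c_0}\prod_{v|p}(h_n,h_{n+1}).
\end{equation}
The ideal $\mathfrak a\subset A_0$ has height two. Indeed $h_n$ is non-zero modulo $\varpi$, and by \eqref{eq:h} the polynomials $h_n,h_{n+1}$ have no common zero in characteristic zero.

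We next choose finitely many pairs $(\theta,\mathsf y)$. Fix $\epsilon>0$.
\begin{itemize}
\item By Corollary~\ref{cor:upper} i) and its proof, there is a pair whose value $N_0$ does not vanish at $f$.
\item Let $P\not\ni p$ be a height one prime of $A$ lying under a prime divisor of $N_0$. Choose $\theta$ such that $U(\theta,Y)/\mathsf u$ is non-zero modulo $P$. By Lemma~\ref{lem:generic}, after an enlargement the $e_\theta(z_{\kappa\psi_0})$ are non-zero modulo $P$ as well. So finitely many choices of $\mathsf y$ ensure that, at each geometric component of $P$, some $N(\theta,\mathsf y)$ has order at most that of $\mathsf u$.
\item The elements $L(z)$ and $\alpha\alpha'$ are units over $\cR$. Take $\theta$ of large order, and then $\mathsf y$ with coordinates of large and rapidly increasing orders. We obtain $\mu\big((1-\mathsf y(\sigma)^2)N(\theta,\mathsf y)\big)<\mu(\mathsf u)+\epsilon$.
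\end{itemize}
All enlargements can be made before the characters $\mathsf y$ are chosen in the last two items. A pair chosen before an enlargement remains usable, since $r_i$ changes only by a unit.

Let $\cO'$ be a finite extension of $\cO$ containing all these values, and an element of valuation $\val r_i(f)$. There is an $\cO'$-linear map $\Zpb\to\cO'$ whose extension to $\Qpb$ preserves the valuation of $r_i(f)$. Applying it to $r_i$, we may assume that \eqref{eq:int} holds in $\HH_i\otimes\cO'$.

In the limit we obtain $r\in\mathrm{Frac}(A\otimes\cO')$, regular at $f$, with $\val r(f)=\val r_i(f)$. Since $\mathfrak a$ has height two, $(1-\mathsf y(\sigma)^2)\,r\,N(\theta,\mathsf y)$ lies in $A\otimes\cO'$ for each chosen pair. So $r\mathsf u$ has no poles in characteristic zero, and $\mu(r\mathsf u)>-\epsilon$. Evaluating at $f$ gives $\val r(f)+\val\mathsf u(f)>-\epsilon$, and $\epsilon$ was arbitrary.
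\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}\label{sec:unit}
Let $\nu_1$ be the character in the theorem. Choose a character $\xi$ of odd prime order, not dividing $p$ times the order of $\nu_1$, whose conductor is a prime outside $\Sigma\cup\{p\}$. Theorem~\ref{thmB} is insensitive to enlarging $\Sigma$, so we add this prime to $\Sigma$. Take $\langle\nu_1,\xi\rangle$ as the group of branches.

For each $n$, choose a prime $\ell_0\equiv1\bmod p^n$ modulo which no prime of $\Sigma\cup\{p\}$ is a $p$-th power. We apply the preceding results to $\Sigma\cup\{\ell_0\}$, with $\Delta$ of order $p^n$, and with $\nu_1(\tau_0)\ne1$ and $\xi(\tau_0)\ne1$.

Write $\cO[\Delta]=\cO[[Z]]/((1+Z)^{p^n}-1)$. Along a subsequence of $n$, the elements $u_\nu$ converge to elements $\tilde u_\nu\in\cO[[T,Z]]$. If $\nu=\nu_1$ or $\nu\in\langle\nu_1\rangle\xi$, then Corollary~\ref{cor:upper} i) applies with $\eta=1$. It shows that $u_\nu|_{Z=0}$ is non-zero and independent of $\ell_0$ up to a unit. So $\tilde u_\nu\ne0$ for these $\nu$.

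Fix $b\ge1$ and $e\in\{0,1\}$. Let $\fX$ consist of the characters $\nu\eta$ with $\nu\in\langle\nu_1\rangle$ and $\eta^{p^b}=1$. Apply Theorem~\ref{thm:ineq} with $\psi_0=\xi^e\eta_0$, where $\eta_0$ has order greater than $p^b$, and use Corollary~\ref{cor:upper} ii). Let first $n$, and then the order of $\eta_0$, tend to infinity. We find
\begin{equation}\label{eq:amp}
\sum_{\nu\in\langle\nu_1\rangle}d(\nu)+\sum_{\nu\in\langle\nu_1\rangle}\ \sum_{\zeta^{p^b}=1,\ \zeta\ne1}\val\tilde u_\nu(0,\zeta-1)\le p^b\sum_{\nu\in\langle\nu_1\rangle}\mu(\tilde u_{\nu\xi^e}).
\end{equation}
The first sum is finite and does not depend on $b$. For $e=1$ the right-hand side is finite, so every $\tilde u_\nu$ is non-zero.

Now take $e=0$, and let $u'_\nu$ be $\tilde u_\nu$ divided by the largest possible power of $\varpi$. Then \eqref{eq:amp} says that $\sum_\nu\sum_{\zeta\ne1}\val u'_\nu(0,\zeta-1)$ is bounded independently of $b$. If some $u'_\nu$ were not a unit, this sum would be at least $\sum_{\zeta\ne1}\min(\val\varpi,\val(\zeta-1))$, which tends to infinity with $b$. So every $u'_\nu$ is a unit.

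It follows that $u=u_{\nu_1}|_{Z=0}$ is a unit of $\Lambda[1/p]$. By Corollary~\ref{cor:upper} i), the class $z_f$ is non-zero at $\eta=1$. Hence $H^2$ is torsion and $H^1$ has rank one. By the definition of $z_f$, the quotient of $H^1$ by it has the same characteristic ideal as $H^2$. Up to a unit which accounts for the modulus of the Gauss sum, we take $\mathbf z=uz_f$. The interpolation formula follows from Corollary~\ref{cor:upper} i) and Lemma~\ref{lem:wach} i). \qed

\section{Analytic main conjectures}\label{sec:final}
We now deduce Theorem~\ref{thmA}. In this section $\sim$ means equality up to a unit of $\Lambda[1/p]$, on a fixed component of weight space.

\subsection{The components with $\chi(-1)\ne(-1)^j$}
On such a component, the twists of $V$ are those of $\Ad\rho_f(1)\otimes\nu^{-1}$, where $\nu=\epsilon_f\chi^{-1}\omega^{j-k-1}$. This character satisfies the hypotheses of Theorem~\ref{thmB}. Write $L^{\geom,\Sigma}$ and $L^\Sigma_{\rm KL}$ for the numerator and denominator in \eqref{eq:Lp}.

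\begin{proposition}\label{prop:compare}
We have $\cL_\lambda(\mathbf z)\sim L^{\geom,\Sigma}/L^\Sigma_{\rm KL}$.
\end{proposition}
\begin{proof}
Let $\lambda^*$ be the other root. Let $\mathrm{BF}^{\lambda,\lambda}$ and $\mathrm{BF}^{\lambda,\lambda^*}$ be the unbounded Beilinson--Flach classes of \cite{LZ16}, for $f$ and the newform attached to $f\otimes\chi^{-1}$. Let $\log_{k+1}$ be the product of the logarithms vanishing at the characters $x^r\theta$, for $0\le r\le k$ and $\theta$ of finite order. We use the following facts from \cite[\S\S3.4, 3.6]{BLLV}.
\begin{itemize}
\item[(a)] $\cL_{\lambda,\lambda}(\mathrm{BF}^{\lambda,\lambda})=0$, and $\cL_{\lambda,\lambda^*}(\mathrm{BF}^{\lambda,\lambda})\sim\cL_{\lambda,\lambda}(\mathrm{BF}^{\lambda,\lambda^*})\sim C_c\log_{k+1}L^{\geom}$.
\item[(b)] $\mathrm{BF}^{\lambda,\lambda^*}$ has order of growth $k+1$. At each $x^r\theta$ with $0\le r\le k$ and $\theta\ne1$, it is a multiple of $\mathrm{BF}^{\lambda,\lambda}$.
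\end{itemize}
The classes $\mathbf z$ and $\bc$ form a basis of the Iwasawa cohomology of the tensor product over $\mathrm{Frac}\,\Lambda$. We have $\cL_{\lambda,\lambda}(\mathbf z)=\cL_\lambda(\mathbf z)\ne0$ and $\cL_{\lambda,\lambda}(\bc)=0$. By Coleman's theorem, $\cL_{\lambda,\lambda^*}(\bc)\sim\log_{k+1}L^\Sigma_{\rm KL}$. So (a) gives
\[
\mathrm{BF}^{\lambda,\lambda}=\mathsf b\,\bc,\qquad \mathsf b\sim C_cL^{\geom}/L^\Sigma_{\rm KL}.
\]
Let $\mathsf b'$ be the coefficient of $\mathbf z$ in $\mathrm{BF}^{\lambda,\lambda^*}$. By (b), it vanishes at all but finitely many zeros of $\log_{k+1}$, and has at most the same growth. Thus $\mathsf b'/\log_{k+1}\in\mathrm{Frac}\,\Lambda$. By (a) again, $\mathsf b'\cL_\lambda(\mathbf z)\sim\log_{k+1}L^\Sigma_{\rm KL}\,\mathsf b$. Hence $\mathsf b/\cL_\lambda(\mathbf z)\in\mathrm{Frac}\,\Lambda$.

At $x^k\theta$, with $\theta$ of conductor $p^n$, the class $\mathrm{BF}^{\lambda,\lambda}$ is $(\lambda^2\chi^{-1}(p))^{-n}$ times a motivic class, up to a constant \cite[\S3.5]{LZ16}. The proof of Proposition~\ref{prop:unit} applies to this class, with the two newforms in place of the depleted forms. Its only effect is to restore the imprimitive Euler factors $L^{\geom}/L^{\geom,\Sigma}$, and to change the Gauss sum by a constant, a value of $\theta$ and the $n$-th power of a root of unity.

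Compare the result with Theorem~\ref{thmB}, keeping $n$ in one residue class. The ratio $\mathsf b/\cL_\lambda(\mathbf z)$ agrees with a unit multiple of $C_cL^{\geom}/L^{\geom,\Sigma}$ at infinitely many characters. Both lie in $\mathrm{Frac}\,\Lambda$, so they are equal.
\end{proof}

Pottharst's Selmer complex is the fibre of the map from Iwasawa cohomology with ramification in $\Sigma\cup\{p\}$ to the local quotients. At $\ell\in\Sigma$, the quotient by the unramified condition has determinant $L_\ell(\Sym^2f\otimes\chi^{-1},s)^{-1}$.

At $p$, the quotient by $\DD_\lambda^+$ is a cyclotomic twist of a crystalline module of rank one and weight $0$. Its Frobenius eigenvalue has complex absolute value $p^{-k-1}$. So its Iwasawa $H^2$ vanishes, and on $H^1$ the map $\cL_\lambda=1-\vp$ has kernel and cokernel with the same characteristic ideal.

By Theorem~\ref{thmB}, the Selmer complex therefore has torsion cohomology, and its determinant is generated by
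\[
\cL_\lambda(\mathbf z)\prod_{\ell\in\Sigma}L_\ell(\Sym^2f\otimes\chi^{-1},s).
\]
By Proposition~\ref{prop:compare} this is \eqref{eq:Lp}. The cohomology vanishes in degrees $0$ and $3$ by \textbf{(Im)}. It vanishes in degree $1$ because it embeds in a torsion-free module. This proves Theorem~\ref{thmA} on these components.

\subsection{The components with $\chi(-1)=(-1)^j$}
Let $\bar f=f\otimes\epsilon_f^{-1}$ and $\bar\lambda=\lambda/\epsilon_f(p)$. The substitution
\[
(f,\lambda,\chi,s)\longmapsto(\bar f,\bar\lambda,\chi^{-1},2k+3-s)
\]
preserves our hypotheses and exchanges the two kinds of components. It exchanges the twists of $V$ with their Tate duals, and $\DD^+_\lambda$ with its orthogonal complement. By duality for Selmer complexes \cite{Pot}, it preserves the torsion property and the characteristic ideal of $\widetilde H^2_\Iw$. It remains to see that it preserves \eqref{eq:Lp} up to a unit.

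Choose Coleman families through $f_\lambda$ and $f_\lambda\otimes\chi^{-1}$, together with their conjugate families. The three-variable geometric $L$-function interpolates completed Rankin--Selberg $L$-values at a Zariski dense set of points; see \cite{LZ16} or \cite[\S3.2]{AL}. The Euler factor at $p$ and the Petersson norm in that formula are invariant under the substitution. So the complex functional equation shows that the two $\Sigma$-depleted functions differ by a sign and by the product of the local $\gamma$-factors at $\Sigma$. These factors interpolate over the families \cite[Theorem 1.1]{HM}, so the identity specialises to $(f_\lambda,f_\lambda\otimes\chi^{-1})$.

Divide by the functional equation of $L^\Sigma_{\rm KL}$. The remaining $\gamma$-factors are those of $\Sym^2f\otimes\chi^{-1}$. Their $L$-factors cancel against the product in \eqref{eq:Lp}, and their $\varepsilon$-factors are units. This completes the proof of Theorem~\ref{thmA}. \qed

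\begin{thebibliography}{BLLV}
\bibitem[AL]{AL} A.~Arlandini and D.~Loeffler, \emph{On the factorisation of the $p$-adic Rankin--Selberg $L$-function in the supersingular case}, arXiv:2103.16380.
\bibitem[Be1]{Ber03} L.~Berger, \emph{Bloch and Kato's exponential map: three explicit formulas}, Doc. Math., Extra Vol. (2003).
\bibitem[Be2]{Ber04} L.~Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. \textbf{140} (2004).
\bibitem[BC]{BC} F.~Brunault and M.~Chida, \emph{Regulators for Rankin--Selberg products of modular forms}, Ann. Math. Qu\'e. \textbf{40} (2016).
\bibitem[BG]{BG} D.~Burns and C.~Greither, \emph{On the equivariant Tamagawa number conjecture for Tate motives}, Invent. Math. \textbf{153} (2003).
\bibitem[BL]{BL} K.~B\"uy\"ukboduk and A.~Lei, \emph{Rank-two Euler systems for symmetric squares}, arXiv:1809.10004.
\bibitem[BLLV]{BLLV} K.~B\"uy\"ukboduk, A.~Lei, D.~Loeffler and G.~Venkat, \emph{Iwasawa theory for Rankin--Selberg products of $p$-non-ordinary eigenforms}, Algebra Number Theory \textbf{13} (2019).
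\bibitem[BLV]{BLV} K.~B\"uy\"ukboduk, A.~Lei and G.~Venkat, \emph{Iwasawa theory for symmetric squares of non-$p$-ordinary eigenforms}, arXiv:1807.11517.
\bibitem[Da]{Das} S.~Dasgupta, \emph{Factorization of $p$-adic Rankin $L$-series}, Invent. Math. \textbf{205} (2016).
\bibitem[De]{Dee} J.~Dee, \emph{$\Phi$-$\Gamma$ modules for families of Galois representations}, J. Algebra \textbf{235} (2001).
\bibitem[DR]{DR} P.~Deligne and K.~Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. \textbf{59} (1980).
\bibitem[DFG]{DFG} F.~Diamond, M.~Flach and L.~Guo, \emph{The Tamagawa number conjecture of adjoint motives of modular forms}, Ann. Sci. \'Ecole Norm. Sup. \textbf{37} (2004).
\bibitem[EG]{EG} M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\vp,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. \textbf{215}, 2023.
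\bibitem[FJ]{FJ} G.~Faltings and B.~Jordan, \emph{Crystalline cohomology and $\mathrm{GL}(2,\QQ)$}, Israel J. Math. \textbf{90} (1995).
\bibitem[GJ]{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978).
\bibitem[HM]{HM} D.~Helm and G.~Moss, \emph{Deligne--Langlands gamma factors in families}, arXiv:1510.08743.
\bibitem[KLZ]{KLZ} G.~Kings, D.~Loeffler and S.~L.~Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. \textbf{5} (2017).
\bibitem[Ki]{Kis} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. \textbf{21} (2008).
\bibitem[KN]{KN} D.~Kriz and A.~C.~Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, preprint, 2023.
\bibitem[KRV]{KRV} D.~Kundu, J.~Ray and S.~Vigni, \emph{Euler systems and the symmetric square of a Hida family}, arXiv:2607.12679.
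\bibitem[LLZ]{LLZ} A.~Lei, D.~Loeffler and S.~L.~Zerbes, \emph{Euler systems for Rankin--Selberg convolutions of modular forms}, Ann. of Math. \textbf{180} (2014).
\bibitem[LZ1]{LZ14} D.~Loeffler and S.~L.~Zerbes, \emph{Iwasawa theory and $p$-adic $L$-functions over $\Zp^2$-extensions}, Int. J. Number Theory \textbf{10} (2014).
\bibitem[LZ2]{LZ16} D.~Loeffler and S.~L.~Zerbes, \emph{Rankin--Eisenstein classes in Coleman families}, Res. Math. Sci. \textbf{3} (2016).
\bibitem[LZ3]{LZ19} D.~Loeffler and S.~L.~Zerbes, \emph{Iwasawa theory for the symmetric square of a modular form}, arXiv:1512.03678.
\bibitem[LZ4]{LZ23} D.~Loeffler and S.~L.~Zerbes, \emph{An Euler system for the adjoint of a modular form}, arXiv:2312.04665.
\bibitem[LZ5]{LZ25} D.~Loeffler and S.~L.~Zerbes, \emph{Ultra-Kolyvagin systems and non-ordinary Selmer groups}, arXiv:2511.08793.
\bibitem[NT]{NT} J.~Newton and J.~A.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, arXiv:1912.11265.
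\bibitem[Po]{Pot} J.~Pottharst, \emph{Analytic families of finite-slope Selmer groups}, Algebra Number Theory \textbf{7} (2013).
\bibitem[Sc]{Sch} C.-G.~Schmidt, \emph{$p$-adic measures attached to automorphic representations of $\mathrm{GL}(3)$}, Invent. Math. \textbf{92} (1988).
\bibitem[Sh]{Shi85} G.~Shimura, \emph{On Eisenstein series of half-integral weight}, Duke Math. J. \textbf{52} (1985).
\bibitem[So]{Sou} D.~Soudry, \emph{The $L$ and $\gamma$ factors for generic representations of $\mathrm{GSp}(4,k)\times\mathrm{GL}(2,k)$ over a local non-Archimedean field $k$}, Duke Math. J. \textbf{51} (1984).
\bibitem[Sw]{Swe} N.~Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.
\bibitem[TU]{TU} J.~Tilouine and E.~Urban, \emph{Integral period relations and congruences}, arXiv:1811.11166.
\bibitem[Ur]{Urb} E.~Urban, \emph{On Euler systems for adjoint Hilbert modular Galois representations}, J. Th\'eor. Nombres Bordeaux \textbf{33} (2021).
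\bibitem[Xu]{Xu} R.~Xu, \emph{Higher-rank Euler system arguments without big-image hypotheses}, arXiv:2612.43967.
\end{thebibliography}
\end{document}
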